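\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsfonts}
\usepackage{fullpage}
\usepackage{hyperref}

\title{Induced Ramsey Numbers of Trees versus Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\def\rind{r_{\mathrm{ind}}}
\def\tv{d_{\mathrm{TV}}}
\def\ply{\operatorname{ply}}

\begin{document}

\begin{abstract}
The \emph{induced Ramsey number} $\rind(H_1,H_2)$ is the least order of a graph that contains a red induced $H_1$ or a blue induced $H_2$ however its edges are coloured red and blue. In 1998, Kohayakawa, Pr\"omel and R\"odl proved that $\rind(T,H) \le (k^2t^4)^{1+o(1)}$ for every tree $T$ with $k$ vertices and every graph $H$ with $t$ vertices. We determine the correct exponents when $H$ is a clique, by showing that
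$$\rind(T,K_t) = (kt^2)^{1+o(1)}$$
as $kt \to \infty$, uniformly over all trees with $k \ge 3$ vertices and all $t \ge 2$. For arbitrary $H$ we improve their bound to $(kt^3)^{1+o(1)}$. Both results follow from the construction of a nearly complete bipartite graph $B$, with parts of size $M$, in which every subgraph of average degree $kM^{\eps}$ contains every $k$-vertex tree as an induced subgraph of $B$.
\end{abstract}

\maketitle

\section{Introduction}

Given a graph $G$ with red and blue edges, a \emph{red induced copy} of $H$ is an induced subgraph of $G$ that is isomorphic to $H$ and has only red edges. Blue induced copies are defined likewise. The \emph{induced Ramsey number} $\rind(H_1,H_2)$ is the least order of a graph $G$ in which every such colouring produces a red induced copy of $H_1$ or a blue induced copy of $H_2$. That these numbers are finite was shown in the 1970s by Deuber~\cite{D75}, by Erd\H{o}s, Hajnal and P\'osa~\cite{EHP} and by R\"odl~\cite{R73}. Good estimates came much later: an exponential upper bound, conjectured by Erd\H{o}s, was obtained only in 2025, by Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM}.

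Our subject is the case in which one of the two graphs is a tree. For ordinary Ramsey numbers, a theorem of Chv\'atal~\cite{C77} gives
$$r(T,K_t) = (k-1)(t-1)+1$$
for every tree $T$ with $k$ vertices, so the shape of the tree plays no role. In the induced setting the shape does matter. The diagonal number $\rind(T,T)$ is linear in $k$ for stars, for paths (Haxell, Kohayakawa and \L uczak~\cite{HKL}) and for all trees of bounded degree (Gir\~ao and Hurley~\cite{GH}, and Hunter and Sudakov~\cite{HS}). However, Fox and Sudakov~\cite{FS} proved that it is superlinear for trees containing both a star and a matching of linear size. A general upper bound of $k^{2+o(1)}$ was given by Beck~\cite{B90}.

The off-diagonal problem was studied in 1998 by Kohayakawa, Pr\"omel and R\"odl~\cite{KPR}, who proved that
\begin{equation}\label{eq:KPR}
\rind(T,H) = O\bigg( k^2 t^4 \Big( \frac{\log (kt^2)}{\log\log\log (kt^2)} \Big)^2 \bigg)
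\end{equation}
for every tree $T$ with $k$ vertices and every graph $H$ with $t$ vertices. They conjectured that the growth in $t$ remains polynomial if $T$ is replaced by any fixed graph, and this was recently confirmed in~\cite{ACFK,ZKM}. For general trees, however, \eqref{eq:KPR} has to our knowledge not been improved, even when $H$ is a clique. In the other direction, Gorgol~\cite{G19} showed that
\begin{equation}\label{eq:Gorgol}
\rind(T,K_t) \ge \big( \alpha(T) - 1 \big) \binom{t}{2} + t,
\end{equation}
and that equality holds for stars; see also~\cite{AG} for stars versus other graphs. Since $\alpha(T) \ge k/2$, the induced analogue of Chv\'atal's theorem was thus known to have order between $kt^2$ and roughly $k^2t^4$.

Our main theorem shows that the lower bound gives the right exponents, for every tree and for all relative sizes of $k$ and $t$.

\begin{thm}\label{thm:clique}
For every $\eps > 0$ there is $C > 0$ such that
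$$\frac{kt^2}{16} \le \rind(T,K_t) \le C kt^2 (kt)^{\eps}$$
for every tree $T$ with $k \ge 3$ vertices and every $t \ge 2$.
\end{thm}

For an arbitrary graph $H$ we obtain the optimal exponent of $k$, and lower the exponent of $t$ in~\eqref{eq:KPR} from four to three. We do not know whether it can be lowered to two.

\begin{thm}\label{thm:general}
For every $\eps > 0$ there is $C > 0$ such that
$$\rind(T,H) \le C t \big( k \cdot \max\{t,e(H)\} \big)^{1+\eps} \le C (kt^3)^{1+\eps}$$
for every tree $T$ with $k$ vertices and every graph $H$ with $t$ vertices.
\end{thm}

Both upper bounds come from a density theorem. Recall that every graph of average degree $2k$ contains every tree with $k$ vertices. We show that, inside a suitable dense graph, a slightly larger degree forces an induced copy.

\begin{thm}\label{thm:density}
For every $\eps > 0$ and infinitely many $M \in \N$, there is a bipartite graph $B$, with parts of size $M$ and at least $(1-\eps)M^2$ edges, that has the following property. For each $k \in \N$ and each tree $T$ with $k$ vertices, every subgraph of $B$ of average degree at least $kM^\eps$ contains a copy of $T$ that is induced in $B$.
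\end{thm}

The factor $M^\eps$ cannot be replaced by a constant, by the result of~\cite{FS} mentioned above. The closest earlier results are those of Alon, Moitra and Sudakov~\cite{AMS}, who constructed nearly complete graphs on $M$ vertices that decompose into induced matchings of size $M^{1-o(1)}$, and of Gir\~ao and Hurley~\cite{GH}, who proved a density theorem for induced trees of bounded degree in sparse graphs. It is essential for our applications that the subgraph in Theorem~\ref{thm:density} may contain only a polynomially small proportion of the edges of $B$. For the same reason, the theorem gives the correct dependence on the number of colours of the $q$-colour induced Ramsey number $\rind(T;q)$.

\begin{cor}\label{cor:multi}
For every $\eps > 0$ there is $C > 0$ such that $qk/4 \le \rind(T;q) \le C(qk)^{1+\eps}$ for every tree $T$ with $k \ge 3$ vertices and every $q \ge 2$.
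\end{cor}

Here is an outline of the proof of Theorem~\ref{thm:density}. Using a depth-first ordering, we first encode the vertices of $T$ by short words with blank entries, so that two vertices are adjacent exactly when their words do not contradict each other (Proposition~\ref{prop:model}). The positions of the blanks are governed by a homomorphism from $T$ to a tree of polylogarithmic size, which we call the template. A convexity argument, in the spirit of Behrend~\cite{B46} and of~\cite{AMS}, then turns words into vectors in such a way that contradictory words have an atypical difference. We join two vertices of $B$ if their difference is typical under every map in a small family of linear maps. This family is a randomness extractor, so for any subgraph of large minimum degree, however it is placed in $B$, one of the maps spreads its neighbourhoods almost uniformly. This gives many homomorphic copies of the template in the subgraph, and from these we assemble an induced copy of $T$, one vertex at a time.

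Section~\ref{sec:lower} contains the colourings that give the lower bounds. In Section~\ref{sec:upper} we derive the upper bounds from an algebraic form of Theorem~\ref{thm:density}. The encoding is constructed in Section~\ref{sec:model}, and the density theorem is proved in Section~\ref{sec:density}. Section~\ref{sec:open} lists some questions that remain.

\section{Colourings: proof of the lower bounds}\label{sec:lower}

The lower bounds are not new, but their proofs are short and we include them. The first is a slightly weaker form of Gorgol's inequality~\eqref{eq:Gorgol}.

\begin{prop}\label{prop:lower}
If $T$ is a tree with $k \ge 3$ vertices and $t \ge 2$, then
$$\rind(T,K_t) > \big( \alpha(T)-1 \big) \binom{t}{2} \ge \frac{kt^2}{16}.$$
\end{prop}

\begin{proof}
Set $a = \alpha(T) - 1$, so that $a \ge \lceil k/2 \rceil - 1 \ge k/4$. We show by induction on $t \ge 1$ that every graph $G$ with at most $a\binom{t}{2}$ vertices has a colouring with no red induced $T$ and no blue $K_t$. If $t = 1$ then $G$ has no vertices, so let $t \ge 2$.

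If $G$ has $a$ disjoint copies of $K_{t-1}$, then let $U$ be their union, and colour $G - U$ using the induction hypothesis for $t-1$. Otherwise, let $U$ be the union of a maximal family of disjoint copies of $K_{t-1}$, and colour $G - U$ blue. In both cases, colour the edges inside $U$ red and the edges leaving $U$ blue. A blue clique has at most one vertex in $U$ and at most $t-2$ vertices outside $U$. Since $T$ is connected, a red induced copy of $T$ would have to lie in $U$, which is impossible because $\alpha(G[U]) \le a$.
\end{proof}

\begin{prop}\label{prop:lower:multi}
If $T$ is a tree with $k \ge 3$ vertices, then $\rind(T;q) > q \lfloor (k-1)/2 \rfloor \ge qk/4$.
\end{prop}

\begin{proof}
Given a graph with at most $q \lfloor (k-1)/2 \rfloor$ vertices, split its vertex set into parts $V_1,\ldots,V_q$ of size at most $(k-1)/2$. Give colour $i + j \pmod q$ to the edges between $V_i$ and $V_j$, including when $i = j$. Each monochromatic component meets at most two parts, and so has fewer than $k$ vertices.
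\end{proof}

\section{From density to colourings: the proofs of Theorems~\ref{thm:clique} and~\ref{thm:general}}\label{sec:upper}

For a set $Z \subset \F_p^D$, let $B(Z)$ be the bipartite graph whose left and right parts are copies of $\F_p^D$, and in which a left vertex $x$ is joined to a right vertex $y$ if $y - x \in Z$. The next statement, proved in Section~\ref{sec:density}, is a more precise version of Theorem~\ref{thm:density}.

\begin{thm}\label{thm:density:precise}
For every $0 < \eps \le 1/2$ there is a prime $p$ with the following property. Let $D$ be sufficiently large and set $M = p^D$. Then there is $Z \subset \F_p^D$, with $|Z| \ge (1-\eps)M$, such that for each $k \in \N$ and each tree $T$ with $k$ vertices, every subgraph of $B(Z)$ of average degree at least $kM^\eps$ contains a copy of $T$ that is induced in $B(Z)$.
\end{thm}

The algebraic form allows us to combine copies of $B(Z)$ by planting a graph along lines, as in the construction of Ruzsa and Szemer\'edi~\cite{RS}.

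\begin{prop}\label{prop:plant}
For every $\eps > 0$ there is $C > 0$ with the following property. Let $F$ and $H$ be graphs with $e(F) \ge 1$, and let $m \ge v(F)$. Suppose that every red-blue colouring of $F$ with no blue induced $H$ has at least $e(F)/m$ red edges. Then
$$\rind(T,H) \le C \, v(F) \, (km)^{1+\eps}$$
for every tree $T$ with $k$ vertices.
\end{prop}

\begin{proof}
Choose $0 < \eps' \le 1/2$ with $1/(1-\eps') \le 1 + \eps$, and apply Theorem~\ref{thm:density:precise} with $\eps'$. Take the least permitted $D$ for which $M = p^D$ satisfies $M^{1-\eps'} \ge 2km$, so that $v(F) \le M \le C(km)^{1+\eps}$. Identify $\F_p^D$ with the additive group of the field $\F_M$, and choose distinct elements $\lambda_i \in \F_M$ for $i \in V(F)$.

Let $G$ be the graph on $V(F) \times \F_M$ in which $(i,x)$ and $(j,y)$ are adjacent if and only if
$$ij \in E(F) \qquad \text{and} \qquad \frac{y-x}{\lambda_j - \lambda_i} \in Z.$$
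For each $ij \in E(F)$, the subgraph $G_{ij}$ induced by $\{i,j\} \times \F_M$ is isomorphic to $B(Z)$. For each $(x,z) \in \F_M \times Z$, the set $\{ (i, x + \lambda_i z) : i \in V(F) \}$ induces a copy of $F$, and each edge of $G$ lies in exactly one of these $M|Z|$ copies.

Consider a colouring of $G$ with no blue induced $H$. Each of these copies of $F$ has at least $e(F)/m$ red edges, so some $G_{ij}$ has at least $M|Z|/m$ red edges. The red subgraph of $G_{ij}$ then has average degree at least $|Z|/m \ge M/(2m) \ge kM^{\eps'}$. It therefore contains a copy of $T$ that is induced in $G_{ij}$, and hence in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
The lower bound is Proposition~\ref{prop:lower}. If a colouring of $K_{2t}$ has at most $t$ red edges, then deleting one end of each leaves a blue $K_t$. Since $\binom{2t}{2}/(2t) < t$, the upper bound follows from Proposition~\ref{prop:plant} with $F = K_{2t}$ and $m = 2t$.
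\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $H$ has no edges then $\rind(T,H) \le t$. Otherwise, apply Proposition~\ref{prop:plant} with $F = H$ and $m = \max\{t,e(H)\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
The lower bound is Proposition~\ref{prop:lower:multi}. For the upper bound, choose $\eps'$, $M$ and $Z$ as in the proof of Proposition~\ref{prop:plant}, with $m = q$. In any $q$-colouring of $B(Z)$, some colour has average degree at least $|Z|/q \ge kM^{\eps'}$.
\end{proof}

\section{Encoding a tree by words}\label{sec:model}

A \emph{word} of length $\ell$ over an alphabet $\Sigma$ is an element of $(\Sigma \cup \{*\})^\ell$, where $*$ denotes a blank. Its \emph{support} is the set of positions that are not blank. Two words are \emph{compatible} if they agree on the intersection of their supports. We write $\Sigma_b = \{0,\ldots,b-1\}$.

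A \emph{$(b,\ell)$-model} of a tree $T$ consists of a tree $\Phi$ (the \emph{template}), a set $J_a \subset [\ell]$ for each node $a$ of $\Phi$, a homomorphism $\varphi \colon T \to \Phi$, and a word $w(v)$ of length $\ell$ over $\Sigma_b$ for each $v \in V(T)$, such that
\begin{itemize}
\item[$(i)$] the support of $w(v)$ is $J_{\varphi(v)}$;
\item[$(ii)$] distinct vertices $u,v$ are adjacent in $T$ if and only if $w(u)$ and $w(v)$ are compatible.
\end{itemize}
We write $|\Phi|$ for the number of nodes of $\Phi$. The aim of this section is to find a model with short words and a very small template.

\begin{prop}\label{prop:model}
There is an absolute constant $c_0$ such that, if $L \in \N$ and $b$ is sufficiently large in terms of $L$, then every tree with at most $b^L$ vertices has a $(b,L+c_0)$-model with $|\Phi| \le (\log b)^{L+2}$.
\end{prop}

We start from the heavy path decomposition of Sleator and Tarjan~\cite{ST} and an assignment of intervals to vertices, tools that are familiar from adjacency labelling schemes (see, e.g.,~\cite{ADK}). Most of the work goes into keeping the template small.

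Fix a tree $T$ with $k \le b^L$ vertices, and root it. For each vertex with children, call one child with the most descendants \emph{heavy}, and the other children \emph{light}. A path from the root contains at most $\lambda := \lceil L \log_2 b \rceil$ light vertices. Identify $V(T)$ with $\{0,\ldots,k-1\}$ by listing the vertices in the order in which they are discovered by a depth-first search that always visits the heavy child last. The set $T_v$ consisting of $v$ and its descendants is then an interval beginning at $v$.

For $0 \le j \le L$, a \emph{cell of height $j$} is a set $\{ib^j,\ldots,(i+1)b^j-1\}$ with $0 \le i < b^{L-j}$. Any two cells are nested or disjoint. Let $Q_j(v)$ be the cell of height $j$ that contains $v$. A cell $Q$ of height $j \ge 1$ has $b - 1$ \emph{cut points}, namely the points $x$ for which $x-1$ and $x$ lie in different subcells of $Q$ of height $j-1$.

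The \emph{rank} $\rho(v)$ is the least $j$ with $T_v \subset Q_j(v)$. It does not increase as we move away from the root. A \emph{piece} is a maximal subtree on which the rank is constant, and its \emph{top} is its vertex nearest to the root. If $v$ is a top, set $h(v) = \rho(v)$. Otherwise, let $h(v)$ be the least $j$ for which $Q_j(v)$ contains all children of $v$. In both cases $h(v) \le \rho(v)$, and $Q_{h(v)}(v)$ contains $v$ and its children. Finally, for a function $f \colon V(T) \to \{0,\ldots,L\}$, define
$$\ply(f) := \max_x \big| \big\{ v \in V(T) : x \in Q_{f(v)}(v) \big\} \big|.$$

\begin{lemma}\label{lem:cells}
The following statements hold.
\begin{itemize}
\item[$(a)$] Each piece has at most $b$ vertices at any given depth.
\item[$(b)$] If $v$ has a light child in its own piece, then $h(v) = \rho(v)$.
\item[$(c)$] $\ply(h) \le (L+1)(\lambda+2)b$.
\end{itemize}
\end{lemma}

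\begin{proof}
Consider a set of vertices of rank $j$ that lie in one cell of height $j$, none being a descendant of another. This set has at most $b$ elements. Indeed, this is trivial if $j = 0$, and otherwise the intervals $T_v$ are disjoint and each contains a cut point of the cell. This proves~$(a)$. It also shows that a given cell equals $Q_{h(v)}(v)$ for at most $b$ tops $v$, since a top cannot be a descendant of another top of the same rank.

For $(b)$, let $u$ be such a light child. The cell $Q_{h(v)}(v)$ contains $v$ and its heavy child, and hence also $T_u$, which lies between them. Thus $h(v) \ge \rho(u) = \rho(v)$.

For $(c)$, let $Q$ be a cell of positive height, and let $v$ be a vertex, not a top, with $Q_{h(v)}(v) = Q$. By the minimality of $h(v)$, we have $v < x \le v'$ for some cut point $x$ of $Q$, where $v'$ is the heavy child of $v$. So $v$ is an ancestor of $x$, and either $x = v'$ or the path from $v$ to $x$ passes through a light child of $v$. For each $x$ this leaves at most $\lambda + 1$ choices of $v$. Including the tops, every cell therefore equals $Q_{h(v)}(v)$ for at most $(\lambda+2)b$ vertices $v$, and every point lies in $L+1$ cells.
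\end{proof}

Next we replace $h$ by a function that varies slowly within each piece. Call a vertex \emph{even} or \emph{odd} according to the parity of its distance from the top of its piece. For an even vertex $v$ of a piece $K$, define
$$g(v) := \max_{u \in K} \Big( h(u) - \max\big\{ 0, \lfloor d(u,v)/2 \rfloor - 1 \big\} \Big),$$
where $d$ is the distance in $T$. For an odd vertex $v \in K$, let $g(v)$ be the maximum of $g$ over the neighbours of $v$ in $K$, all of which are even.

\begin{lemma}\label{lem:smooth}
We have $h \le g \le \rho$. Moreover, the following statements hold.
\begin{itemize}
\item[$(a)$] If $v,v'$ are even vertices of one piece and $d(v,v') = 2$, then $|g(v) - g(v')| \le 1$.
\item[$(b)$] If $u$ has a light child in its own piece $K$, then $g(v) = \rho(v)$ for every even $v \in K$ with $d(u,v) \le 2$.
\item[$(c)$] $\ply(g) \le (L+1)(4L+9) b \cdot \ply(h)$.
\end{itemize}
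\end{lemma}

\begin{proof}
If $u$ and $v$ lie in one piece, $v$ is even and $d(u,v) \le 2$, then $g(v) \ge h(u)$. This gives $g \ge h$ and, by Lemma~\ref{lem:cells}$(b)$, statement $(b)$. The bound $g \le \rho$ and statement $(a)$ are immediate from the definition.

For $(c)$, fix a cell $Q$ of height $j$, and suppose that $Q_{g(v)}(v) = Q$. By the definition of $g$, the piece of $v$ contains a vertex $u$ with $h(u) \ge j$ and $d(u,v) \le 2L+4$. Choose such a $u$ as close to $v$ as possible, and let $v = v_0,\ldots,v_m = u$ be the path between them. Consecutive cells in the sequence $Q_{h(v_i)}(v_i)$ intersect, the first meets $Q$, and all but the last have height less than $j$. By induction, all but the last are contained in $Q$. The last one therefore meets $Q$, and so contains it. Thus, given $Q$, there are at most $\ply(h)$ choices for $u$, and then at most $(4L+9)b$ choices for $v$, by Lemma~\ref{lem:cells}$(a)$. Summing over the $L+1$ cells that contain a given point proves $(c)$.
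\end{proof}

We now fold each piece into a small tree $\Psi$. Start with the comb on $\{0,\ldots,\lambda\} \times \{0,\ldots,L\}$ in which $(i,0)$ is joined to $(i+1,0)$, and $(i,j)$ is joined to $(i,j+1)$. Call its nodes \emph{hubs}. To obtain $\Psi$, subdivide each edge once, and attach two pendant leaves to each hub. Then $\Psi$ has maximum degree at most $5$, and $|\Psi| \le 4(\lambda+1)(L+1)$. The \emph{level} of the hub $(i,j)$ is $j$, and the level of any other node is the least level of an adjacent hub.

Let us say that a homomorphism is \emph{star-like} if the edges mapped to any one edge form a star forest.

\begin{lemma}\label{lem:fold}
Each piece $K$ has a star-like homomorphism $\psi \colon K \to \Psi$ that maps its top to $(0,0)$, and maps each $v \in K$ to a node of level $\rho(v) - g(v)$.
\end{lemma}

\begin{proof}
We work downwards from the top, where $g = \rho$, and map even vertices to hubs. Suppose that an even vertex $u$ has been mapped to $(i,j)$, and let $v \in K$ be a child of $u$. Let $S$ be the (possibly empty) set of children of $v$ in $K$. There are three cases.
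\begin{itemize}
\item[$(1)$] The vertex $v$ is light. By Lemma~\ref{lem:smooth}$(b)$, we have $j = 0$ and $g = \rho$ on $S$. Map $S$ to $(i+1,0)$, and $v$ to the node between $(i,0)$ and $(i+1,0)$.
\item[$(2)$] The vertex $v$ is heavy, and $g(v') \ne g(u)$ for some $v' \in S$. By Lemma~\ref{lem:smooth}$(b)$, the set $S$ contains no light vertex, so $S = \{v'\}$. By Lemma~\ref{lem:smooth}$(a)$, the number $j' = \rho(v') - g(v')$ equals $j \pm 1$. Map $v'$ to $(i,j')$, and $v$ to the node between $(i,j)$ and $(i,j')$.
\item[$(3)$] The vertex $v$ is heavy, and $g = g(u)$ on $S$. Map $S$ to $(i,j)$. Map $v$ to the first or the second pendant leaf at $(i,j)$, according as its distance from the top is $1$ or $3$ modulo $4$.
\end{itemize}
The first coordinate increases only at light vertices, so it never exceeds $\lambda$. In each case all vertices receive the correct level.

To see that $\psi$ is star-like, it suffices to find, for each edge $e$ of $\Psi$, an end of $e$ such that each vertex mapped to that end lies in at most one edge mapped to $e$. In case $(1)$, the only neighbour of $v$ mapped to $(i,0)$ is its parent, and a vertex mapped to $(i+1,0)$ has no neighbour mapped to $\psi(v)$ other than possibly its parent. In case $(2)$, the vertex $v$ has just one neighbour in $K$ at each of the two hubs. In case $(3)$, the only neighbours of an even vertex that can be mapped to pendant leaves are its parent and its heavy child, and these are not mapped to the same leaf. The three cases use disjoint sets of edges of $\Psi$, so the lemma follows.
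\end{proof}

It remains to put the pieces together and write down the words.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let the nodes of $\Phi$ be the sequences
$$\big( (\rho_1,a_1),\ldots,(\rho_m,a_m) \big),$$
where $m \ge 1$, the $a_i$ are nodes of $\Psi$, the number $\rho_1$ is the rank of the root, and $\rho_1 > \cdots > \rho_m \ge 0$. Join two sequences if one is obtained from the other by replacing $a_m$ with a neighbour in $\Psi$, or by appending a term $(\rho_{m+1},(0,0))$. Thus $\Phi$ is a tree built from copies of $\Psi$, and
$$|\Phi| \le 2^L |\Psi|^{L+1} \le (\log b)^{L+2}.$$
Let $\Phi_0$ be the tree defined in the same way on the sequences $(a_1,\ldots,a_m)$ with $1 \le m \le L+1$, omitting the ranks. It has maximum degree at most $7$.

Given $v \in V(T)$, let $v_1,\ldots,v_m = v$ be the last vertices of the successive pieces on the path from the root to $v$, and set
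$$\varphi(v) := \big( (\rho(v_i),\psi(v_i)) \big)_{i=1}^m \qquad \text{and} \qquad \varphi_0(v) := \big( \psi(v_i) \big)_{i=1}^m.$$
These are homomorphisms to $\Phi$ and $\Phi_0$. Moreover, $\varphi_0$ is star-like: for edges inside pieces this follows from Lemma~\ref{lem:fold}, and for edges between pieces it holds because a top has only one parent. Note that $\varphi(v)$ determines $\varphi_0(v)$, the value $g(v)$, and the parity of the depth of $v$.

Greedily colour the edges of $\Phi_0$ with colours from $[100]$ so that any two edges that meet, or are joined by an edge, have different colours. (Each edge conflicts with at most $84$ others.) Give each edge of $T$ the colour of its image. Two edges of $T$ of the same colour that meet have the same image, so each colour class is a star forest. Fix a centre in each of these stars.

Let $I(v)$ be the set of colours of the edges of $\Phi_0$ at $\varphi_0(v)$, so that $1 \le |I(v)| \le 7$. For $r \in I(v)$, let $z_r(v)$ be the centre of the star of colour $r$ containing $v$, or $v$ itself if there is no such star. By the choice of the colouring,
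\begin{equation}\label{eq:edge}
I(u) \cap I(v) = \{r\} \quad \text{and} \quad z_r(u) = z_r(v) \qquad \text{for each edge $uv$ of colour $r$.}
\end{equation}
Set $S(v) := \{v\} \cup \{ z_r(v) : r \in I(v) \}$ and $Q(v) := Q_{g(v)}(v)$. Since $g \ge h$, the cells $Q(u)$ and $Q(v)$ intersect whenever $uv \in E(T)$.

\begin{claim}\label{claim:names}
There is a map $\nu \colon V(T) \to \Sigma_b^3$ that is injective on $S(u) \cup S(v)$ whenever $Q(u) \cap Q(v) \ne \emptyset$.
\end{claim}

\begin{proof}[Proof of claim]
For $z \in V(T)$, consider the cells $Q(v)$ with $z \in S(v)$. One of them is $Q(z)$, and all of them meet $Q(z)$, so the largest of them contains the others. Call it $Q^+(z)$. Since $|S(v)| \le 8$ for each $v$, Lemmas~\ref{lem:cells} and~\ref{lem:smooth} show that each point lies in $Q^+(z)$ for at most
$$8 \ply(g) = O_L\big( b^2 \log b \big) \le b^3$$
vertices $z$. Considering the vertices in non-increasing order of $|Q^+(z)|$, we may therefore choose $\nu$ greedily so that $\nu(z) \ne \nu(z')$ whenever $z \ne z'$ and $Q^+(z) \cap Q^+(z') \ne \emptyset$. This suffices, because $Q^+(z) \supset Q(u) \cap Q(v)$ for all $z \in S(u) \cup S(v)$.
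\end{proof}

The word $w(v)$ consists of four parts.
\begin{itemize}
\item[(W1)] $L$ positions, holding the $L - g(v)$ most significant of the $L$ digits of $v$ in base $b$, followed by $g(v)$ blanks.
\item[(W2)] For each $r \in [100]$, three positions, holding $\nu(z_r(v))$ if $r \in I(v)$, and blank otherwise.
\item[(W3)] For each of the two parities, three positions, holding $\nu(v)$ if the depth of $v$ in $T$ has that parity, and blank otherwise.
\item[(W4)] For each non-empty $I \subset [100]$, one position, holding $1$ if $I(v) = I$, holding $0$ if $I(v) \cap I = \emptyset$, and blank otherwise.
\end{itemize}
The length is $L + c_0$ for an absolute constant $c_0$, and the support of $w(v)$ depends only on $\varphi(v)$. This defines the sets $J_a$; for nodes outside the image of $\varphi$ we choose them arbitrarily.

The parts (W1) of $w(u)$ and $w(v)$ are compatible if and only if $Q(u) \cap Q(v) \ne \emptyset$. Together with~\eqref{eq:edge}, this shows that adjacent vertices have compatible words. Conversely, let $u \ne v$ have compatible words. By (W1) and Claim~\ref{claim:names}, the map $\nu$ is injective on $S(u) \cup S(v)$. By (W3), the depths of $u$ and $v$ therefore have opposite parities. By (W4) there is a colour $r \in I(u) \cap I(v)$, and by (W2) we have $z_r(u) = z_r(v)$. Each of $u$ and $v$ is equal or adjacent to this vertex, and by parity exactly one of them is equal to it. Hence $uv \in E(T)$.
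\end{proof}

\section{The density theorem: the proof of Theorem~\ref{thm:density:precise}}\label{sec:density}

We need three lemmas. The first converts letters into vectors. It rests on the convexity idea of Behrend~\cite{B46}, combined with concentration of measure as in~\cite{AMS}. A vector in $\F_p^n$ is \emph{balanced} if each element of $\F_p$ occurs in exactly $n/p$ coordinates.

\begin{lemma}\label{lem:code}
For every $0 < \gamma < 1/10$ there are an odd prime $p$ and $n_0 \in \N$ with the following property. For each sufficiently large multiple $n$ of $n_0$, there are an alphabet $\cC$ with $|\cC| \ge p^{(1-4\gamma)n}$, maps $\alpha,\beta \colon \cC \cup \{*\} \to \F_p^n$ that are injective on $\cC$, and a set $F_n \subset \F_p^n$, such that
\begin{itemize}
\item[$(a)$] $F_n$ is invariant under permutations of the coordinates, and $|F_n| \le e^{-\gamma^2 n/p^4} p^n$;
\item[$(b)$] $\beta(c') - \alpha(c)$ is balanced if $c = c'$ or $* \in \{c,c'\}$;
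\item[$(c)$] $\beta(c') - \alpha(c) \in F_n$ for all distinct $c,c' \in \cC$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p$ be a large prime, and set $r = \lfloor \gamma p \rfloor$ and $n_0 = p^2 r$. Split the $n$ coordinates into $p^2$ groups of equal size, indexed by $(i,j) \in \{0,\ldots,p-1\}^2$. Let $z$ and $y$ be the vectors that are equal to $i$ and to $j$, respectively, on the group $(i,j)$. Call this group \emph{active} if $r \le i < p - r$.

Consider the integer vectors that vanish outside the active groups, and take each of the values $0,\ldots,r-1$ equally often on each active group. There are at least $r^{(1-2\gamma)n - o(n)}$ of them, and each is within Hamming distance $\gamma n$ of at most $2^n r^{\gamma n}$ of them. We may thus greedily choose a set $\cC$ of such vectors, with pairwise Hamming distances at least $\gamma n$, such that
$$|\cC| \ge 2^{-n} r^{(1-3\gamma)n - o(n)} \ge p^{(1-4\gamma)n}.$$
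Working modulo $p$, define $\alpha(c) = c$ and $\beta(c) = c + z$ for $c \in \cC$, and set $\alpha(*) = -y$ and $\beta(*) = y$.

The differences in $(b)$ are $z$, $2y$, $z + c + y$ and $y - c$, where $c \in \cC$. The first two are clearly balanced. So are the other two, since for each fixed $i$ the multiset of values of $c$ on the group $(i,j)$ does not depend on $j$.

For $x \in \F_p^n$, let $f(x)$ be the sum of the squares of its coordinates, viewed as integers in $\{0,\ldots,p-1\}$, and set $F_n = \{ x : f(x) \ge f(z) + \gamma n \}$. Since $z$ is balanced, $f(z)$ is the mean of $f$, and so $(a)$ follows from Hoeffding's inequality. Finally, let $c,c' \in \cC$ be distinct. The integer vector $z + c' - c$ has entries in $\{0,\ldots,p-1\}$, and $\langle z,c \rangle = \langle z,c' \rangle$, so
$$f(z + c' - c) = f(z) + \|c' - c\|_2^2 \ge f(z) + \gamma n.$$
This proves $(c)$.
\end{proof}

The second lemma provides a linear strong extractor. Such objects are well known, and we derive the version we need from the following theorem of Guruswami, Umans and Vadhan~\cite[Theorem~3.3]{GUV}.

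\begin{thm}[Guruswami, Umans and Vadhan]\label{thm:GUV}
Let $q$ be a prime power, let $D,m,h \ge 2$ be integers, and let $E \in \F_q[Y]$ be irreducible of degree $D$. For $y \in \F_q$ and $f \in \F_q[Y]$ of degree less than $D$, define
$$\Gamma_y(f) := \big( (f^{h^i} \bmod E)(y) \big)_{i=0}^{m-1} \in \F_q^m.$$
Then every set $S$ of at most $h^m$ such polynomials satisfies
$$\sum_{y \in \F_q} |\Gamma_y(S)| \ge \big( q - (D-1)(h-1)m \big) |S|.$$
\end{thm}

As observed by Cheraghchi~\cite{C10}, if $q$ and $h$ are powers of the same prime $p$, then each $\Gamma_y$ is $\F_p$-linear. We write $\tv$ for total variation distance, and $U_S$ for a uniformly random element of a set $S$.

\begin{lemma}\label{lem:extractor}
Let $p$ be an odd prime, let $D$ be sufficiently large, and set $s = \lceil D^{1/3} \rceil$. For each $1 \le n \le D$ there is a non-empty list $\Pi$ of at most $p^{4s^2}$ linear maps $\F_p^D \to \F_p^n$ such that
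$$\frac{1}{|\Pi|} \sum_{\pi \in \Pi} \tv\big( \pi(U_S), U_{\F_p^n} \big) \le 2^{-s}$$
for every $S \subset \F_p^D$ with $|S| \ge p^{n + 3s^2}$.
\end{lemma}

\begin{proof}
Set $h = p^{s^2}$, $q = p^{s^2+s}$ and $m = \lceil n/s^2 \rceil + 2$, so that $m \le s + 2$ and $n + 2s^2 \le ms^2 \le n + 3s^2$. The uniform distribution on $S$ is an average of uniform distributions on subsets of size $h^m$, so by convexity it is enough to consider sets with $|S| = h^m$.

View the elements of $\F_p^D$ as coefficient vectors of polynomials over $\F_q$, and identify $\F_q^m$ with $\F_p^{N}$, where $N = m(s^2+s)$. For each $y \in \F_q$, choose a set $S_y \subset \F_p^N$ of size $h^m$ that contains $\Gamma_y(S)$. By Theorem~\ref{thm:GUV},
\begin{equation}\label{eq:condense}
\frac1q \sum_{y} \tv\big( \Gamma_y(U_S), U_{S_y} \big) \le \frac1q \sum_y \bigg( 1 - \frac{|\Gamma_y(S)|}{|S|} \bigg) \le Dm p^{-s}.
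\end{equation}

For each element $\zeta$ of the field of order $p^{2s^2}$, let $W_\zeta = \{ \chi \in \F_p^N : \sum_i \chi_i \zeta^{i-1} = 0 \}$. This subspace has dimension at least $N - 2s^2 \ge n$, so we may choose an $n \times N$ matrix $\Lambda_\zeta$ whose rows are linearly independent elements of $W_\zeta$. Fix $y$, and write $\widehat{\mu}(\chi) = \E \exp\big( 2\pi \mathrm{i} \langle \chi, U_{S_y} \rangle / p \big)$. By the Cauchy--Schwarz inequality and Parseval's identity,
$$\tv\big( \Lambda_\zeta U_{S_y}, U_{\F_p^n} \big)^2 \le \sum_{0 \ne \chi \in W_\zeta} |\widehat{\mu}(\chi)|^2 \qquad \text{and} \qquad \sum_{\chi \in \F_p^N} |\widehat{\mu}(\chi)|^2 = \frac{p^N}{h^m} = p^{ms}.$$
Each $\chi \ne 0$ lies in $W_\zeta$ for at most $N$ values of $\zeta$. The average of $\tv( \Lambda_\zeta U_{S_y}, U_{\F_p^n})$ over $\zeta$ is therefore at most $(N p^{ms - 2s^2})^{1/2}$. Let $\Pi$ be the list of all $p^{3s^2+s}$ maps $\Lambda_\zeta \circ \Gamma_y$. By~\eqref{eq:condense} and the triangle inequality, the average in the statement is at most
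$$Dmp^{-s} + \big( N p^{2s - s^2} \big)^{1/2} \le 2^{-s},$$
since $p \ge 3$ and $D$ is large.
\end{proof}

The third lemma builds a copy of $T$ out of random copies of its template. Given a model, a node $a$ of its template, and $c \in \cC^\ell$, let $c|_a$ be the word obtained from $c$ by making all positions outside $J_a$ blank.

\begin{lemma}\label{lem:embed}
Let $T$ have a $(b,\ell)$-model with template $\Phi$ and homomorphism $\varphi$, let $R$ be a graph on a finite set $V$, and let $\cC$ be a finite alphabet with
\begin{equation}\label{eq:alphabet}
|\cC| \ge 100 \, \ell \, b \, |\Phi|^2 \log W, \qquad \text{where} \quad W := 2|\Phi||V||\cC|^{2\ell}.
\end{equation}
Let $c$ be uniform on $\cC^\ell$, and let $(x_a)_{a \in V(\Phi)}$ be random elements of $V$ such that
\begin{itemize}
\item[$(a)$] for each $a$, the conditional distribution of $x_a$ given $c$ depends only on $c|_a$;
\item[$(b)$] with probability at least $1/2$, the map $a \mapsto x_a$ is a homomorphism from $\Phi$ to $R$.
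\end{itemize}
Then there are a homomorphism $v \mapsto y_v$ from $T$ to $R$, and words $\omega(v)$ over $\cC$, such that
\begin{equation}\label{eq:possible}
\P\big( c|_{\varphi(v)} = \omega(v) \text{ and } x_{\varphi(v)} = y_v \big) > 0
\end{equation}
for every $v \in V(T)$, and $\omega(u)$ and $\omega(v)$ are incompatible for all distinct non-adjacent $u,v$.
\end{lemma}

\begin{proof}
We may assume that the probability space is finite and that every outcome has positive probability. A \emph{state} is a triple $(a,\omega,x)$ for which the event $\{ c|_a = \omega, \, x_a = x \}$ is non-empty, and we identify the state with this event. Set $\theta = 1/(4|\Phi|)$.

Begin with $\cE$ equal to the event in $(b)$. As long as some state $X$ satisfies $0 < \P(\cE \mid X) < \theta$, replace $\cE$ by $\cE \setminus X$. Each state is used at most once, and the states with a given node $a$ are disjoint, so the total loss is at most $\theta|\Phi| = 1/4$. Hence the final event $\cE$ has probability at least $1/4$. Call a state \emph{live} if it meets $\cE$. Every live state $X$ satisfies $\P(\cE \mid X) \ge \theta$.

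For a live state $X = (a,\omega,x)$, let $Y_X \subset \cC^{[\ell] \setminus J_a}$ be the set of values taken on $\cE \cap X$ by the restriction of $c$ to $[\ell] \setminus J_a$. By $(a)$, this restriction is uniformly distributed given $X$, so $Y_X$ has density at least $\theta$. Similarly, the set $Y_0 \subset \cC^\ell$ of values taken by $c$ on $\cE$ has density at least $\theta$.

\begin{claim}\label{claim:hit}
For each $i \in [\ell]$ there are disjoint sets $\cC_i(0),\ldots,\cC_i(b-1) \subset \cC$ with the following property. If $Y \subset \cC^I$ is $Y_0$ or one of the sets $Y_X$, and $z \in \Sigma_b^I$, then $Y$ meets $\prod_{i \in I} \cC_i(z_i)$.
\end{claim}

\begin{proof}[Proof of claim]
Set $r = \lceil 8|\Phi| \log W \rceil$. By~\eqref{eq:alphabet}, we have $br \le |\cC|$ and $\ell r/|\cC| \le \theta/2$. Choose independent uniformly random injections $\iota_i \colon \Sigma_b \times [r] \to \cC$, and set $\cC_i(j) = \iota_i(\{j\} \times [r])$.

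Fix $Y$ and $z$, and reveal the points $(\iota_i(z_i,m))_{i \in I}$ for $m = 1,\ldots,r$ in turn. Given the earlier points, each is uniform on a set that omits a proportion at most $\ell r/|\cC|$ of $\cC^I$, and so lies in $Y$ with probability at least $\theta/2$. The probability that all of them miss $Y$ is thus at most $(1 - \theta/2)^r < 1/W$. There are at most $(|\Phi||V||\cC|^\ell + 1) b^\ell \le W$ pairs $(Y,z)$, so the claim follows from the union bound.
\end{proof}

Say that a word $\omega$ over $\cC$ \emph{represents} a word $w$ over $\Sigma_b$ if they have the same support and $\omega_i \in \cC_i(w_i)$ for each $i$ in that support. We will choose, for each $v \in V(T)$, a live state $X_v = (\varphi(v),\omega(v),y_v)$ such that $\omega(v)$ represents the word $w(v)$ of the model.

For the first vertex $v$, fill in the blanks of $w(v)$ to obtain some $z \in \Sigma_b^\ell$. By Claim~\ref{claim:hit}, applied to $Y_0$, there is an outcome in $\cE$ in which $c$ represents $z$. Let $\omega(v)$ and $y_v$ be the values of $c|_{\varphi(v)}$ and $x_{\varphi(v)}$ in this outcome.

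Now suppose that states have been chosen on a subtree, and let $v$ be a new vertex with a neighbour $u$ in that subtree. Since $w(u)$ and $w(v)$ are compatible, some $z \in \Sigma_b^\ell$ extends both. Apply Claim~\ref{claim:hit} to $Y_{X_u}$ and the restriction of $z$ to $[\ell] \setminus J_{\varphi(u)}$. As $\omega(u)$ represents $w(u)$, we obtain an outcome in $\cE \cap X_u$ in which $c$ represents $z$. Define $\omega(v)$ and $y_v$ from this outcome as before. Then $X_v$ is live and $\omega(v)$ represents $w(v)$. Moreover $y_uy_v \in E(R)$, since the outcome lies in $\cE$ and $\varphi(u)\varphi(v) \in E(\Phi)$.

This defines a homomorphism satisfying~\eqref{eq:possible}. If $u$ and $v$ are distinct and non-adjacent, then $w(u)$ and $w(v)$ are incompatible. Since the sets $\cC_i(0),\ldots,\cC_i(b-1)$ are disjoint, $\omega(u)$ and $\omega(v)$ are incompatible too.
\end{proof}

With these lemmas we can define the set $Z$ and verify its properties.

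\begin{proof}[Proof of Theorem~\ref{thm:density:precise}]
Choose $L \in \N$ and $0 < \gamma < 1/10$ so that $\ell := L + c_0$ satisfies
\begin{equation}\label{eq:constants}
\frac{\ell}{(1-5\gamma)L} \le 1 + \frac{\eps}{4},
\end{equation}
and let $p$ and $n_0$ be given by Lemma~\ref{lem:code}. Implicit constants below depend only on $\eps$. Let $D$ be large, and set $M = p^D$, $s = \lceil D^{1/3} \rceil$ and $\eta = 2^{-s}$.

Call a multiple $n$ of $n_0$ \emph{admissible} if $\eps D/(2L) \le n \le D/\ell$. For each admissible $n$, let $F_n$ be given by Lemma~\ref{lem:code}, and let $\Pi_n$ be the list of maps $\F_p^D \to \F_p^{\ell n}$ given by Lemma~\ref{lem:extractor}. We regard an element of $\F_p^{\ell n}$ as a sequence of $\ell$ \emph{blocks} in $\F_p^n$. Define $Z$ to be the set of $z \in \F_p^D$ such that, for every admissible $n$ and every surjective $\pi \in \Pi_n$, no block of $\pi(z)$ lies in $F_n$. A surjective linear map sends the uniform distribution to the uniform distribution, so
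$$1 - \frac{|Z|}{M} \le D \cdot p^{4s^2} \cdot \ell \cdot \exp\bigg( - \frac{\gamma^2 \eps D}{2Lp^4} \bigg) \le \eps.$$

Let $T$ be a tree with $k$ vertices, and consider a subgraph of $B(Z)$ of average degree at least $kM^\eps$. Note that $kM^\eps \le M$. Pass to a subgraph $R$ of minimum degree at least $kM^\eps/2$. Set $b = \lceil (kM^{\eps/2})^{1/L} \rceil$, and let $n$ be the least multiple of $n_0$ with $p^{(1-5\gamma)n} \ge b$. Then $n \ge \eps D/(2L)$, and~\eqref{eq:constants} gives $p^{\ell n} = O\big( (kM^{\eps/2})^{1+\eps/4} \big) = O(kM^{3\eps/4})$. It follows that
\begin{equation}\label{eq:degree}
p^{\ell n + 3s^2} \le kM^\eps/2,
\end{equation}
and in particular $n$ is admissible. Set $A = \F_p^{\ell n}$, and let $\cC$, $\alpha$ and $\beta$ be given by Lemma~\ref{lem:code}. By Proposition~\ref{prop:model}, the tree $T$ has a $(b,\ell)$-model with $|\Phi| = D^{O(1)}$.

Our first task is to choose a suitable map from $\Pi_n$. Let $xy$ be a uniformly random edge of $R$, with $x$ on the left, and let $U$ be an independent uniform element of $A$. Given either end of the edge, the other end is uniform on its neighbourhood in $R$. By~\eqref{eq:degree} and Lemma~\ref{lem:extractor}, there is therefore $\pi \in \Pi_n$ for which the numbers
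$$\eta_1 := \tv\big( (x,\pi y), (x,U) \big) \qquad \text{and} \qquad \eta_2 := \tv\big( (\pi x,y), (U,y) \big)$$
satisfy $\eta_1 + \eta_2 \le 2\eta$. Then $\tv(\pi x, U) \le \eta_2$, so $\pi$ is surjective, and $(\pi x,\pi y)$ is within distance $2\eta$ of the uniform distribution on $A^2$.

For $\xi \in A$, let $\mu_\xi$ be the distribution of $x$ given that $\pi x = \xi$, and let $\mu'_\xi$ be the distribution of $y$ given that $\pi y = \xi$. If the conditioning event is empty, take any distribution on the copy of $\pi^{-1}(\xi)$ in the relevant part. Let $\delta(\xi,\xi')$ be the minimum, over all couplings of $\mu_\xi$ and $\mu'_{\xi'}$, of the probability that the two vertices do not form an edge of $R$.

\begin{claim}\label{claim:coupling}
The average of $\delta$ over $A^2$ is at most $6\eta$.
\end{claim}

\begin{proof}[Proof of claim]
Given $(x,y)$, sample $\tilde{x}$ from $\mu_{\pi x}$. Resampling the first coordinate in this way preserves the distribution of $(x,U)$, and cannot increase total variation distance. Hence $(\tilde{x},\pi y)$ is within distance $\eta_1$ of $(x,U)$, and so within distance $2\eta_1$ of $(x,\pi y)$.

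Let $d_1(\xi,\xi')$ be the distance between $\mu_\xi$ and the distribution of $x$ given that $(\pi x,\pi y) = (\xi,\xi')$. Since $\pi\tilde{x} = \pi x$, we have just shown that $\E \, d_1(\pi x,\pi y) \le 2\eta_1$. The corresponding quantity $d_2$ for $y$ satisfies $\E \, d_2(\pi x,\pi y) \le 2\eta_2$. Conditionally on $(\pi x,\pi y) = (\xi,\xi')$, couple $x$ optimally with a sample from $\mu_\xi$, and $y$ optimally with a sample from $\mu'_{\xi'}$. Since $xy$ is always an edge of $R$, this shows that $\delta \le d_1 + d_2$, and thus $\E \, \delta(\pi x,\pi y) \le 4\eta$. As $0 \le \delta \le 1$, passing to the uniform distribution on $A^2$ costs at most a further $2\eta$.
\end{proof}

Next we place the words in $A$. Let $\sigma \colon A \to A$ permute the coordinates of each block independently and uniformly at random, and let $\tau$ be an independent uniform element of $A$. For a word $\omega$ of length $\ell$ over $\cC$, define
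$$\bar\alpha(\omega) := \tau + \sigma\big( \alpha(\omega_1),\ldots,\alpha(\omega_\ell) \big) \qquad \text{and} \qquad \bar\beta(\omega) := \tau + \sigma\big( \beta(\omega_1),\ldots,\beta(\omega_\ell) \big).$$
Suppose that $\omega$ and $\omega'$ are compatible. By Lemma~\ref{lem:code}$(b)$, the pair $(\bar\alpha(\omega),\bar\beta(\omega'))$ is uniform on the set of pairs $(\xi,\xi')$ for which every block of $\xi' - \xi$ is balanced. This set has density at least $(n+1)^{-p\ell}$ in $A^2$, since the balanced frequency vector is the most likely of at most $(n+1)^p$ possibilities for a block. By Claim~\ref{claim:coupling}, it follows that
$$\E \, \delta\big( \bar\alpha(\omega),\bar\beta(\omega') \big) \le 6\eta (n+1)^{p\ell}.$$

Call the two vertex classes of $\Phi$ left and right, and let $c$ be uniform on $\cC^\ell$. The words $c|_a$ are pairwise compatible, so we may fix $\sigma$ and $\tau$ such that
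\begin{equation}\label{eq:failure}
\E_c \sum_{aa' \in E(\Phi)} \delta\big( \bar\alpha(c|_a), \bar\beta(c|_{a'}) \big) \le 6\eta (n+1)^{p\ell} |\Phi| = 2^{-s} D^{O(1)} \le \frac12,
\end{equation}
where $a$ denotes the left end of each edge.

Given $c$, choose vertices $x_a$ of $B(Z)$ so that $x_a$ has distribution $\mu_{\bar\alpha(c|_a)}$ if $a$ is a left node and $\mu'_{\bar\beta(c|_a)}$ if $a$ is a right node, and so that along each edge of $\Phi$ the joint distribution is a coupling that attains $\delta$. This is possible because $\Phi$ is a tree: we sample the nodes one at a time, each conditionally on its parent. Condition $(a)$ of Lemma~\ref{lem:embed} holds by construction, and condition $(b)$ holds by~\eqref{eq:failure}; here we regard $R$ as a graph on $V = V(B(Z))$. Moreover,
$$|\cC|/b \ge p^{\gamma n} = e^{\Omega(D)} \qquad \text{and} \qquad \ell \, |\Phi|^2 \log W = D^{O(1)},$$
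so~\eqref{eq:alphabet} holds as well. Let $y_v$ and $\omega(v)$ be the vertices and words given by that lemma.

By~\eqref{eq:possible}, if $\varphi(v)$ is a left node then $y_v$ is a left vertex and $\pi y_v = \bar\alpha(\omega(v))$, and otherwise $y_v$ is a right vertex and $\pi y_v = \bar\beta(\omega(v))$. Let $u$ and $v$ be distinct non-adjacent vertices of $T$, and choose $i \in [\ell]$ such that $\omega(u)_i$ and $\omega(v)_i$ are distinct elements of $\cC$. If $y_u$ and $y_v$ lie in the same part, then they are non-adjacent, and they are distinct because $\alpha$ and $\beta$ are injective on $\cC$. If $y_u$ is on the left and $y_v$ is on the right, then the $i$th block of
$$\pi(y_v - y_u) = \bar\beta(\omega(v)) - \bar\alpha(\omega(u))$$
lies in $F_n$, by Lemma~\ref{lem:code}$(a)$ and~$(c)$, and so $y_v - y_u \notin Z$. Thus the homomorphism $v \mapsto y_v$ from $T$ to $R$ is injective, and its image is induced in $B(Z)$.
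\end{proof}

\section{Open Problems}\label{sec:open}

The main question that we leave unanswered concerns general graphs $H$. By Theorems~\ref{thm:clique} and~\ref{thm:general}, the maximum of $\rind(T,H)$ over all $k$-vertex trees and $t$-vertex graphs lies between $kt^2/16$ and $(kt^3)^{1+o(1)}$. Our proof gains a factor of $t$ for cliques because one must colour a proportion $\Omega(1/t)$ of the edges of $K_{2t}$ red to destroy every blue $K_t$, and we have no substitute for this fact in general.

\begin{prob}
Is $\rind(T,H) \le (kt^2)^{1+o(1)}$ for every tree $T$ with $k$ vertices and every graph $H$ with $t$ vertices?
\end{prob}

We have not tried to optimise the factor $(kt)^\eps$ in Theorem~\ref{thm:clique}. The superlinear lower bound of~\cite{FS} concerns the diagonal case, and we do not know whether any such factor is needed against cliques.

\begin{prob}
Is there an absolute constant $C$ such that $\rind(T,K_t) \le Ckt^2$ for every tree $T$ with $k$ vertices? In particular, is $\rind(T,K_3) = O(k)$?
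\end{prob}

Finally, Theorem~\ref{thm:density:precise} uses the structure of $T$ mainly through Proposition~\ref{prop:model}. Analogous encodings for other sparse graphs, such as those of bounded treewidth, might lead to sharp exponents for their off-diagonal induced Ramsey numbers.

\end{document}
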